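\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theor}{Theorem}[section]
\newtheorem{utver}[theor]{Proposition}
\newtheorem{sledst}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[theor]{Example}
\newtheorem{rem}[theor]{Remark}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}
\def\CC{(\mathbb C^*)}\def\CP{\mathbb{CP}}\def\LL{\mathbb L}\def\OO{\mathcal O}
\DeclareMathOperator{\Trop}{Trop}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\dv}{div}

\begin{document}

\begin{center}{\Large\sc Gauss--Bonnet bounds the topology of very affine manifolds}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip
\noindent{\sc Abstract.} The zeros of a generic invariant 1-form on a very affine manifold $U$ count its signed Euler characteristic, also known as the ML degree. We prove that this number, unless it vanishes, bounds the topology of $U$. The sum of the Betti numbers is at most $(12d^2+30d)^d\,|e(U)|$, where $d=\dim U$. The number of handles needed to build $U$ and the number of cones in its tropical characteristic classes are also bounded in terms of $d$ and $e(U)$. Nothing is assumed about the equations of $U$ or its singularities at infinity.

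The Euler characteristic does not bound the degree of $U$, so these are not B\'ezout type estimates. The main tool is a filling inequality: the intersection cohomology of a very affine variety is controlled by the middle Betti number of any smooth dense open subset.

\tableofcontents

\section{Introduction}

{\bf The Gauss--Bonnet number.} A {\it very affine manifold} is a connected smooth closed subvariety $U\subset\CC^n$. We write $d\geq1$ for its dimension and $e(U)$ for its Euler characteristic. By the Gauss--Bonnet theorem of \cite{fk} and \cite{huh}, a generic invariant form
$$w_u=u_1\frac{dx_1}{x_1}+\cdots+u_n\frac{dx_n}{x_n},\qquad u\in\C^n,$$
has exactly $(-1)^de(U)$ zeros on $U$. In statistics this number is called the ML degree. In \cite{est} it is the weight of the lowest of the {\it tropical characteristic classes} $\Trop_jU$, $0\leq j\leq d$. These are the tropical fans of the loci $Z(w_0\wedge\ldots\wedge w_j)\subset U$ where $j+1$ generic invariant 1-forms become dependent.

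How much does this number know about $U$? Two of its values are understood. It is 0 exactly when $U$ is preserved by a subtorus of positive dimension \cite[Theorem 1.11 and Corollary 1.12]{est}. It is 1 exactly when $U$ has a Horn uniformization \cite{huh2}, although this description does not bound the number of factors in the uniformization.

For other values there are answers in two classical families. For a nondegenerate hypersurface, $|e(U)|$ is the lattice volume of the Newton polytope, and there are finitely many lattice polytopes of given dimension and volume \cite{lz}; see \cite{gal} for an extension to mixed volumes. For the complement of a hyperplane arrangement, $|e(U)|$ is the beta invariant, and Swartz bounded the Betti numbers linearly in it \cite[Theorem 5.4]{sw}. The general inequalities known to us, such as those of \cite{lmw}, bound the Betti numbers from below. We bound them from above.

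\begin{theor}\label{thmain}
For every very affine manifold $U$ of dimension $d$ with $e(U)\ne0$,
$$\sum_ib_i(U)\leq C_d\,|e(U)|,\qquad C_d:=(12d^2+30d)^d.$$
More generally, $\sum_i\dim H^i(U,\LL)\leq C_d\cdot\rk\LL\cdot|e(U)|$ if $\LL$ is a complex local system of rank one, or a rational local system with finite monodromy.
\end{theor}

Thus the sum of the Betti numbers and their alternating sum have the same order of magnitude.

\begin{rem}
1. If $e(U)=0$, let $T_0$ be the largest subtorus preserving $U$. Then $U\cong T_0\times(U/T_0)$, and $U/T_0$ is a point or satisfies the hypothesis of the theorem.

2. The constant cannot be smaller than $3^d$, because of $(\C\setminus\{0,1\})^d$.

3. The theorem fails for affine manifolds. The complement of the $k$ curves $xy=1,\ldots,xy=k$ in $\C^2$ has $e=1$ and $b_1=k$.
\end{rem}

{\bf Finiteness.} Beyond rational cohomology we get the following bounds. The function $N$ is not made explicit.

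\begin{theor}[see Section \ref{sfin}]\label{thfin}
There is a function $N(d,k)$ such that every very affine manifold $U$ of dimension $d$ with $|e(U)|=k>0$ has the following properties.

1. A dense Zariski open subset of $U$ is a finite unramified cover of $\CP^d\setminus B$ of degree at most $d^dk$, where $B$ is a hypersurface of degree at most $C_dk$.

2. The support of every class $\Trop_jU$, in particular of $\Trop U$, is a union of at most $N(d,k)$ cones with at most $j$ generators each.

3. There is an exhausting strictly plurisubharmonic Morse function on $U$ with at most $N(d,k)$ critical points.
\end{theor}

Part 3 bounds the Betti numbers over every field, and the numbers of generators and relations of $\pi_1(U)$. Part 1 says that an open piece of $U$ comes from a bounded family. The manifold itself can still be arbitrarily complicated as an algebraic variety.

\begin{exa}\label{exdehn}
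For $a\geq1$, let $U_a\subset\C^2$ be given by $z\ne0$, $t\ne1$, $zt^a\ne1$. The functions $x=1-zt^a$, $y=1-t$ and $z$ form a basis of its units modulo constants. They embed $U_a$ into $\CC^3$ as the surface $z(1-y)^a=1-x$. Its Newton polytope has lattice volume $a$, so the surfaces $U_a$ are pairwise non-isomorphic. Yet $e(U_a)=1$ for all $a$: the part $t\ne0$ is $(\C\setminus\{0,1\})^2$, and the part $t=0$ is $\C^*$.
\end{exa}

The surfaces $U_a$ are different fillings of one surface, much like the Dehn fillings of one hyperbolic 3-manifold. In higher dimensions the filled in locus may be very singular, and we have no bound on its complexity. The next theorem makes such a bound unnecessary.

\medskip
{\bf The filling inequality.}

\begin{theor}[see Section \ref{sfill}]\label{thfill}
Let $V\subset\CC^n$ be an irreducible closed subvariety of dimension $d$, and $U\subset V$ a smooth dense Zariski open subset. Let $\LL$ be a rational local system on $U$ with finite monodromy. Then $IH^i(V,\LL)=0$ for $i>d$, and for $i\leq d$
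$$\dim IH^i(V,\LL)\leq\binom di\binom{d+\lfloor i/2\rfloor}{d}\dim H^d(U,\LL).$$
In particular, $\sum_i\dim IH^i(V,\LL)\leq6^d\dim H^d(U,\LL)$.
\end{theor}

The vanishing is Artin's theorem. The inequality is not formal, because the restriction of cohomology from $V$ to $U$ need not be injective. One recovers an injection, or dually a surjection, after the Mellin transform, which is exact by \cite{gl} and \cite{lmw}. We then use weights to show that only a bounded slice of the transform matters. Hodge structures on Mellin transforms were studied in \cite{ehmw}. In the compact case, numerical inequalities were derived from similar modules in \cite{lp}.

\medskip
{\bf The volume.} To choose the open subset economically, we use the logarithmic volume $\vol U$, recalled in Section \ref{svol}.

\begin{theor}[see Sections \ref{svol} and \ref{supper}]\label{thvol}
Every very affine manifold satisfies $|e(U)|\leq\vol U\leq d^d\,|e(U)|$.
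\end{theor}

The upper bound is a quantitative form of the fact that a logarithmic 1-form on a pair of log general type has a zero. That fact is due to Popa and Schnell \cite{ps} in the compact case and to Wei \cite{wei} in general. Our proof adapts their cyclic cover argument, which goes back to \cite{vz}.

\medskip
{\bf Singular varieties.} The results apply to singular varieties through their complements and open subsets.

\begin{sledst}\label{corsing}
1. Every hypersurface $V\subset\CC^d$ with $e(V)\ne0$, however singular, satisfies $\sum_i\dim H^i_c(V)\leq2^d+C_d|e(V)|$.

2. Let $V\subset\CC^n$ be irreducible of dimension $d$, and let $g\neq0$ be a regular function on $V$ vanishing on its singular locus. If $U=V\setminus\{g=0\}$ has $e(U)\ne0$, then $\sum_i\dim IH^i(V)\leq C_d|e(U)|$.
\end{sledst}

{\bf The structure of the paper.} In Section \ref{svol} we construct an open subset of $U$ with small middle Betti number, and reduce Theorem \ref{thmain} and Corollary \ref{corsing} to Theorems \ref{thfill} and \ref{thvol}. These two are proved in Sections \ref{sfill} and \ref{supper}, independently of each other. Section \ref{sfin} proves Theorem \ref{thfin}, and Section \ref{sdisc} lists what remains open.

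\section{Logarithmic volume}\label{svol}

{\bf Logarithmic forms.} Fix a smooth projective compactification $X\supset U$ whose boundary $D$ is a divisor with simple normal crossings (an {\it snc compactification}). Put $L=K_X+D$. The spaces $H^0(X,mL)$ of logarithmic pluricanonical forms depend only on $U$, and so does
$$\vol U:=\limsup_{m\to\infty}\frac{d!}{m^d}\,h^0(X,mL).$$
We write $\varepsilon(U):=(-1)^{\dim U}e(U)$, also for disconnected manifolds of pure dimension.

Invariant forms on the torus restrict to logarithmic forms on $U$. We use Gauss--Bonnet in the following form \cite[Theorem 1 and Section 2.3]{huh}.

\medskip
\noindent(GB) {\it For generic $u$, the section $w_u$ of $\Omega^1_X(\log D)$ has no zeros on $D$. It has exactly $\varepsilon(U)$ zeros in $U$, all nondegenerate. In particular, $\varepsilon(U)\geq0$.}

\begin{lemma}\label{lvol}
1. If $d+1$ sections of $L$ define a dominant rational map to $\CP^d$, then its degree is at most $\vol U$.

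2. If $0\ne s\in H^0(X,kL)$, then $\vol(U\setminus\{s=0\})\leq(k+1)^d\vol U$.
\end{lemma}
\begin{proof}
1. On a resolution of the map, the pull-back of $L$ is the sum of an effective divisor and the pull-back $H$ of a hyperplane. So $\vol U\geq\vol H=H^d$, which is the degree.

2. A logarithmic $m$-canonical form $\tau$ on $U\setminus\{s=0\}$ has poles of order at most $m$ along the components of $D\cup\{s=0\}$, and no other poles on $X$. Hence $\tau\mapsto s^m\tau$ embeds the space of such forms into $H^0(X,m(k+1)L)$.
\end{proof}

\begin{utver}\label{plow}
We have $\varepsilon(U)\leq\vol U$. If $\varepsilon(U)>0$, then generic invariant $d$-forms $s_0,\ldots,s_d$ have no common zeros on $U$, and the morphism $f=(s_0:\ldots:s_d):U\to\CP^d$ is dominant.
\end{utver}
\begin{proof}
Assume $\varepsilon(U)>0$. Take generic invariant 1-forms $w_0,\ldots,w_d$, and let $\eta_i$ be the wedge product of all of them except $w_i$. Near a zero of $w_0$ the forms $w_1,\ldots,w_d$ are a frame, and the coefficients of $w_0$ in this frame are $\pm\eta_i/\eta_0$. They are local coordinates, because the zero is nondegenerate. So the map $(\eta_0:\ldots:\eta_d)$ is a local isomorphism at $\varepsilon(U)$ points over $(1:0:\ldots:0)$. It is thus dominant of degree at least $\varepsilon(U)$, and Lemma \ref{lvol}.1 gives the inequality.

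Dominance is an open condition on $d+1$ invariant $d$-forms, and we have just seen that it can be satisfied. These forms generate the canonical bundle of $U$, so $d+1$ generic ones have no common zeros.
\end{proof}

{\bf Removing the critical locus.} Assume $\varepsilon(U)>0$, and choose $s_i$ and $f$ as above. In a local trivialization of $L$, set
$$J=\sum_i(-1)^is_i\,ds_0\wedge\ldots\wedge\widehat{ds_i}\wedge\ldots\wedge ds_d.$$
This is a nonzero global section of $K_X+(d+1)L$, and hence of $(d+2)L$. Its zeros in $U$ are the critical points of $f$. Define
$$U':=U\setminus\{J s_0\cdots s_d=0\}.$$
The removed divisor is given by a section of $(2d+3)L$, and $f$ is \'etale on $U'$.

The manifold $U'$ is very affine: it is embedded in a torus by the functions $x_1,\ldots,x_n$, $s_1/s_0,\ldots,s_d/s_0$ and $J/s_0^{d+2}$. To see that the image is closed, suppose that these functions have finite nonzero limits along a sequence in $U'$. The sequence then converges to a point of $U$. Some $s_i$ is nonzero at this point, and therefore so are $J$ and all the other $s_j$.

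The next estimate is the Euler characteristic trick of \cite{katz}.

\begin{utver}\label{ptop}
For every local system $\LL$ on $U'$, we have $\dim H^d(U',\LL)\leq(2d+5)^d\cdot\rk\LL\cdot\vol U$.
\end{utver}
\begin{proof}
Let $F\subset U'$ be the preimage of a generic hyperplane under $f$. Since $U'$ is smooth and $f$ has finite fibers on it, the pair $(U',F)$ is $(d-1)$-connected by the Lefschetz theorem \cite[Part II, Section 1.2]{gm}. Both $U'$ and $F$ are affine, of dimensions $d$ and $d-1$. Therefore $H^i(U',F;\LL)=0$ for $i\ne d$, and $H^d(U',F;\LL)$ surjects onto $H^d(U',\LL)$. This gives
$$\dim H^d(U',\LL)\leq\rk\LL\cdot(-1)^d\bigl(e(U')-e(F)\bigr)=\rk\LL\cdot\varepsilon(U'\setminus F).$$
The manifold $U'\setminus F$ is very affine, and is obtained from $U$ by removing the zeros of a section of $(2d+4)L$. Apply Proposition \ref{plow} to it, and then Lemma \ref{lvol}.2.
\end{proof}

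{\bf Some reductions.}

\smallskip
{\it Deducing Theorem \ref{thmain} from Theorems \ref{thfill} and \ref{thvol}.} Let $\LL$ be rational with finite monodromy. As $U$ is smooth, $IH^i(U,\LL|_{U'})=H^i(U,\LL)$. Apply Theorem \ref{thfill} to $U'\subset U$, then Proposition \ref{ptop}, then Theorem \ref{thvol}:
$$\sum_i\dim H^i(U,\LL)\leq6^d\dim H^d(U',\LL)\leq6^d(2d+5)^d\,d^d\cdot\rk\LL\cdot|e(U)|.$$
The constant is $C_d$.

A complex rank one local system of finite order $m$ is defined over $\Q(e^{2\pi i/m})$. Regarding it as a rational local system multiplies its rank and all its Betti numbers by the degree of this field. So it satisfies the bound too.

Now let $\LL$ be any complex local system of rank one. By \cite{bw}, every locus $\{\LL':\dim H^i(U,\LL')\geq r\}$ of rank one local systems is a finite union of torsion translates of subtori. Take $r=\dim H^i(U,\LL)$ and intersect over all $i$. The intersection is nonempty and of the same form, so it contains a local system of finite order. The bound for that local system implies the bound for $\LL$. \hfill$\square$

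\smallskip
{\it Deducing Corollary \ref{corsing}.} For Part 1, the complement $U=\CC^d\setminus V$ is a very affine manifold with $e(U)=-e(V)$. Combine Theorem \ref{thmain} with Poincar\'e duality on $U$ and the exact sequence of compactly supported cohomology. For Part 2, repeat the chain of inequalities above, applying Theorem \ref{thfill} to $U'\subset V$. \hfill$\square$

\section{The proof of the filling inequality}\label{sfill}

{\bf The unipotent Mellin transform.} On a torus $\CC^m$, let $\Lambda_r$ be the local system of polynomials of degree at most $r$, with rational coefficients, in the functions $t_i=\frac1{2\pi\sqrt{-1}}\log x_i$. Put $\Lambda=\bigcup_r\Lambda_r$. Direct images with compact supports commute with this union.

The next lemma is dual to the exactness theorem of \cite{gl} and \cite{lmw}. We include the short proof.

\begin{lemma}\label{lmel}
If a constructible sheaf $F$ on $\CC^m$ has support of dimension at most $k$, then $H^i_c(\CC^m,F\otimes\Lambda)=0$ for $i>k$.
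\end{lemma}
\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. Let $q:\CC^m\to\CC^{m-1}$ forget the last coordinate, and write $\Lambda=\Lambda'\boxtimes\Lambda''$ accordingly. Then $R^bq_!(F\otimes\Lambda)=\Lambda'\otimes G^b$, where $G^b=R^bq_!(F\otimes\Lambda'')$.

The sheaf $G^0$ is a direct limit of constructible sheaves with supports of dimension at most $k$. The same holds for $G^1$ with $k-1$ in place of $k$, since it is supported where the fibers of the support of $F$ are one-dimensional.

We claim that $G^2=0$. Its stalk is the space of coinvariants of a local system with stalk $A\otimes\Q[t]$ on a Zariski open subset of $\C^*$, where $\dim A<\infty$. A small loop around 0 acts by $P(t)\mapsto\gamma P(t+1)$ for an invertible operator $\gamma$ on $A$. The map $P(t)\mapsto\gamma P(t+1)-P(t)$ is surjective: triangulating $\gamma$ over $\C$ reduces this to the obvious scalar case. So the coinvariants vanish.

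The induction hypothesis and the Leray spectral sequence finish the proof.
\end{proof}

Let $V$ be as in Theorem \ref{thfill}. Choose a homomorphism $\CC^n\to\CC^d$ such that the kernel of its tropicalization meets $\Trop V$ only at 0. Its restriction $p$ to $V$ is proper, hence finite. From now on $\Lambda_r$ and $\Lambda$ denote the pull-backs to $V$ from $\CC^d$.

\begin{sledst}\label{cmel}
For $K\in{}^pD^{\leq0}(V)$, we have $H^i_c(V,K\otimes\Lambda)=0$ for $i>0$. If $K$ is perverse, the same holds for all $i\ne0$.
\end{sledst}
\begin{proof}
The cohomology sheaf of $p_*K$ in degree $-k$ has support of dimension at most $k$, so the first claim follows from Lemma \ref{lmel}. If $K$ is perverse, then $H^i_c(V,K\otimes\Lambda_r)=0$ for $i<0$ by Artin's theorem, as $V$ is affine.
\end{proof}

{\bf Weights.} Put $H=H^1(\CC^d,\Q)=\Q(-1)^d$, a pure Hodge structure of weight 2. The local system $\Lambda_1$ underlies the Kummer variation of mixed Hodge structure, an admissible extension
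$$0\to\Q\to\Lambda_1\to H\to0.$$
So $\Lambda_r=\Sym^r\Lambda_1$ is an admissible variation as well, with $\Lambda_r/\Lambda_{r-1}=\Sym^rH$. The map $\Lambda_1\to H$ induces the de Rham complex in the variables $t_i$:
\begin{equation}\label{ekos}
0\to\Q\to\Lambda_r\to\Lambda_{r-1}\otimes H\to\cdots\to\Lambda_{r-d}\otimes{\textstyle\bigwedge^d}H\to0\qquad(r\geq d).
\end{equation}
It is an exact sequence of variations, compatible with increasing $r$.

Let $I$ be the perverse sheaf on $V$ which is the intermediate extension of $\LL[d]$. We use the following facts from the theory of mixed Hodge modules \cite{saito}.

(a) The groups $H^\bullet_c(V,I\otimes\Lambda_r)$ and $H^\bullet_c(U,\LL\otimes\Lambda_r)$ carry functorial mixed Hodge structures. Each step $W_k$ of the weight filtration is an exact functor.

(b) The Hodge module $I$ is pure of weight $d$, so $H^j_c(V,I)$ has weights at most $d+j$.

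(c) The weights of $H^d_c(U,\LL)$ are nonnegative. Indeed, this group embeds into a sum of copies of $H^d_c$ of a finite cover of $U$.

For the coefficients $\Lambda$, we define $W_k$ as the direct limit over $r$.

\medskip
{\bf Proof of Theorem \ref{thfill}.} Put $M=H^0_c(V,I\otimes\Lambda)$ and $M'=H^d_c(U,\LL\otimes\Lambda)$.

\smallskip
I. {\it The cohomology of $V$ is bounded by a slice of $M$.} Tensor (\ref{ekos}) with $I$, take the spectral sequence of compactly supported cohomology, and pass to the limit over $r$. By Corollary \ref{cmel}, only one row survives. Hence $H^j_c(V,I)$ is the $j$-th cohomology group of the complex
$$M\to M\otimes H\to\cdots\to M\otimes{\textstyle\bigwedge^d}H,$$
compatibly with weights. Apply $W_{d+j}$. By (b), this does not change $H^j_c(V,I)$. Since $\bigwedge^jH$ has weight $2j$, we get
$$\dim H^j_c(V,I)\leq\binom dj\dim W_{d-j}M.$$
A rational local system with finite monodromy is self-dual. So the left hand side equals $\dim IH^{d-j}(V,\LL)$ by Poincar\'e duality.

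\smallskip
II. {\it The space $M$ is a quotient of $M'$.} Let $\iota:U\to V$ be the inclusion. The complex $\iota_!\LL[d]$ lies in ${}^pD^{\leq0}$, and its zeroth perverse cohomology surjects onto $I$. Thus there is a distinguished triangle $K\to\iota_!\LL[d]\to I$ with $K\in{}^pD^{\leq0}$. By Corollary \ref{cmel}, $H^1_c(V,K\otimes\Lambda)=0$. So $M'\to M$ is surjective, and by (a) so is $W_iM'\to W_iM$ for every $i$.

\smallskip
III. {\it The slices of $M'$ are small.} Filter $\Lambda$ by the $\Lambda_r$. By (a),
$$\dim W_iM'\leq\sum_{r\geq0}\dim W_i\bigl(H^d_c(U,\LL)\otimes\Sym^rH\bigr).$$
By (c), the terms with $2r>i$ vanish. Also $\dim H^d_c(U,\LL)=\dim H^d(U,\LL)$. Therefore
$$\dim W_iM'\leq\sum_{r\leq i/2}\binom{d+r-1}{r}\dim H^d(U,\LL)=\binom{d+\lfloor i/2\rfloor}{d}\dim H^d(U,\LL).$$

Combining the three steps with $i=d-j$ gives the inequality of the theorem. The sum of its coefficients is at most $2^d\cdot2^{3d/2}<6^d$. \hfill$\square$

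\section{The proof of the volume inequality}\label{supper}

{\bf Two classical inputs.} The first is the degeneration theorem for cyclic covers \cite[Theorem 3.2 and \S2]{ev}. Let $Y$ be a smooth projective variety with an snc divisor $B$, and let $A$ be a line bundle on $Y$. Let $\tau$ be a section of $A^{N}$ whose divisor is supported on $B$. Put $\Delta=\frac1N\dv\tau$ and $P=A^{-1}(\lfloor\Delta\rfloor)$. Extracting the $N$-th root of $\tau$ defines a rank one local system $\LL_\tau$ on $Y\setminus B$, and
\begin{equation}\label{edeg}
\dim H^k(Y\setminus B,\LL_\tau)=\sum_{p+q=k}\dim H^q\bigl(Y,\Omega^p_Y(\log B)\otimes P\bigr).
\end{equation}

The second is generic vanishing (\cite{gl}, \cite[Theorem 1.2]{lmw}). If $K$ is a perverse sheaf on a torus, then $K\otimes\LL$ has cohomology only in degree 0 for all $\LL$ in a dense Zariski open set of rank one local systems.

\medskip
{\bf Proof of Theorem \ref{thvol}.} The lower bound is Proposition \ref{plow}. Suppose that $\vol U>d^d\varepsilon(U)$. Take a form $w=w_u$ as in (GB), and let $Z$ be its set of zeros.

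\smallskip
I. {\it A pluricanonical form that is very singular at $Z$.} The volume of a divisor is continuous \cite[Theorem 2.2.44]{laz}. So the volume of $L-\delta D$ still exceeds $d^d\varepsilon(U)$ for some rational $\delta>0$. Vanishing to order $md$ at all points of $Z$ imposes at most $\varepsilon(U)(md)^d/d!+O(m^{d-1})$ conditions on a section. Hence, for some $m$, there is a nonzero $\sigma\in H^0(X,mL)$ such that $\dv\sigma\geq m\delta D$ and $\sigma$ has multiplicity at least $md$ at every point of $Z$.

Choose an snc compactification $Y$ of $U_\sigma=U\setminus\{\sigma=0\}$, with boundary $B$ and a morphism $\mu:Y\to X$ that factors through the blow-up of $Z$. The ideal of $Z$ pulls back to $\OO_Y(-E)$ for an effective divisor $E$. Since $Z\cap D=\varnothing$, we have
$$\tfrac1m\,\mu^*\dv\sigma\geq dE+\delta\mu^*D.$$

\smallskip
II. {\it A generic twist.} For $\theta\in\Q^n$, consider the $\Q$-divisor
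$$\Delta=\tfrac1m\,\mu^*\dv\sigma+\sum_i\theta_i\,\mu^*\dv x_i.$$
The divisors of the $x_i$ are supported on $D$, so $\Delta\geq dE$ for small $\theta$. For sufficiently divisible $N$, the divisor $N\Delta$ is defined by the section $\tau=\sigma^{N/m}x^{N\theta}$ of the $N$-th power of $A=\mu^*\OO_X(L)$.

The local system $\LL_\tau$ is a fixed local system on $U_\sigma$, tensored with the Kummer local system of $x^\theta$. The embedding $U_\sigma\to\CC^n$ is affine, so the direct image of a local system, shifted by $d$, is perverse. The Kummer local systems with small rational $\theta$ are Zariski dense among all rank one local systems on the torus. By generic vanishing, we can thus fix a small $\theta$ such that $H^k(U_\sigma,\LL_\tau)=0$ for $k\ne d$. By (\ref{edeg}),
$$H^q\bigl(Y,\Omega^p_Y(\log B)\otimes P\bigr)=0\qquad\text{for }p+q\ne d.$$

Consider the Koszul complex $\mathcal K^\bullet=(\Omega^\bullet_Y(\log B)\otimes P,\ w\wedge)$. The first page of its hypercohomology spectral sequence lies on the diagonal $p+q=d$. Therefore the natural map
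\begin{equation}\label{einj}
H^0(Y,\mathcal K^d)\to\mathbb H^d(Y,\mathcal K^\bullet)
\end{equation}
is injective.

\smallskip
III. {\it An exact subcomplex.} By (GB), the zero scheme of $w$ on $X$ is the reduced set $Z$. So $w$ is a nowhere vanishing section of the vector bundle $F=\mu^*\Omega^1_X(\log D)\otimes\OO_Y(-E)$. Hence the complex
$$\mathcal A^\bullet=\Bigl({\textstyle\bigwedge^\bullet}F\otimes A^{-1}(dE),\ w\wedge\Bigr)$$
is exact. As $\bigwedge^dF=A(-dE)$, its last term is $\mathcal A^d=\OO_Y$.

We have $F\subset\Omega^1_Y(\log B)$, and $A^{-1}(dE)\subset P$ because $\lfloor\Delta\rfloor\geq dE$. These inclusions make $\mathcal A^\bullet$ a subcomplex of $\mathcal K^\bullet$. The section 1 of $\mathcal A^d$ is then a nonzero section of $\mathcal K^d$. Its image under (\ref{einj}) comes from $\mathbb H^d(Y,\mathcal A^\bullet)=0$. This contradicts injectivity. \hfill$\square$

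\section{The proof of the finiteness theorem}\label{sfin}

Throughout this section $\varepsilon(U)=k>0$, and {\it bounded} means bounded in terms of $d$ and $k$.

\medskip
{\bf Proof of Theorem \ref{thfin}.1.} Take the \'etale map $f:U'\to\CP^d$ of Section \ref{svol}. By Lemma \ref{lvol}.1 and Theorem \ref{thvol}, $\deg f\leq\vol U\leq d^dk$.

Let $\bar f:\bar U\to\CP^d$ be the normalization of $\CP^d$ in the function field of $U$. By Zariski's main theorem, $U'$ is open in $\bar U$. Since $U'$ is affine, its complement has pure codimension one. So $B:=\bar f(\bar U\setminus U')$ is a hypersurface, and
$$U_0:=\bar f^{-1}(\CP^d\setminus B)\subset U'$$
is a finite unramified cover of $\CP^d\setminus B$. Note that $B$ contains the coordinate hyperplanes.

To estimate $\deg B$, take $d-1$ generic hyperplanes. Let $\ell$ be their common line and $F_1,\ldots,F_{d-1}$ their preimages in $U'$. The curve $C=\bigcap F_i$ (or $C=U'$ if $d=1$) is smooth and dense in $\bar f^{-1}(\ell)$, and has at most $\deg f$ components. Every point of $\ell\cap B$ lies under a puncture of $C$. Hence $\deg B\leq\varepsilon(C)+2\deg f$.

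For $S\subset\{1,\ldots,d-1\}$, put $F_S=\bigcap_{i\in S}F_i$, with $F_\varnothing=U'$. By inclusion-exclusion,
$$\varepsilon\Bigl(U'\setminus\bigcup F_i\Bigr)=\sum_S\varepsilon(F_S).$$
The components of each $F_S$ are very affine manifolds, so all terms are nonnegative by (GB). One of them is $\varepsilon(C)$. The left hand side is at most $(3d+3)^d\vol U$ by Proposition \ref{plow} and Lemma \ref{lvol}.2. Thus $\deg B\leq((3d+3)^d+2)\,d^dk\leq C_dk$. \hfill$\square$

\medskip
{\bf Families.} The covers $U_0$ form a bounded family in the following sense.

\begin{lemma}\label{lfam}
There are finitely many smooth affine morphisms $\mathcal U\to S$ of affine varieties, depending only on $d$ and $k$, such that every $U_0$ is isomorphic to a fiber of one of them. Each of them has

-- a fiberwise snc compactification;

-- finitely many relative 1-forms spanning the logarithmic 1-forms on every fiber;

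-- a frame of the relative tangent bundle.
\end{lemma}
\begin{proof}
Hypersurfaces $B$ of bounded degree containing the coordinate hyperplanes are parameterized by finitely many irreducible varieties $S$. After shrinking $S$, the complements $\CP^d\setminus B$ form a topologically locally trivial family \cite{ver}. Their fundamental group is finitely generated, so the geometric generic fiber has finitely many connected covers of bounded degree.

These covers, their snc compactifications and bases of their logarithmic forms spread out over an affine variety \'etale over $S$. After further shrinking, the covers specialize to all the connected covers of the same degrees of each fiber, and the forms specialize to bases. The frame is lifted from $\CC^d$. Conclude by Noetherian induction on $S$.
\end{proof}

We will repeatedly use the following description of the coordinates near infinity. Let $Y$ be a smooth variety with an snc compactification and a map $x:Y\to\CC^n$. For a boundary component $D_j$, let $v_j\in\Z^n$ be the vector of orders of $x_1,\ldots,x_n$ along $D_j$. Near a point lying exactly on $D_1,\ldots,D_r$, with local equations $z_1,\ldots,z_r$, we have
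\begin{equation}\label{emon}
x=z_1^{v_1}\cdots z_r^{v_r}\cdot(\text{a vector of invertible functions}).
\end{equation}

{\bf Proof of Theorem \ref{thfin}.2.} The tropical fan of $\overline{x(Y)}$ consists of the vectors $(\nu(x_1),\ldots,\nu(x_n))$, where $\nu$ runs over the real valuations of $\C(Y)$ trivial on $\C$. Apply (\ref{emon}) at the center of $\nu$, and use monomial valuations for the converse. We see that this fan is the union of the cones spanned by $v_1,\ldots,v_r$, one for each stratum of the compactification. The case $Y=U_0$ settles $j=d$.

For $j<d$, let $Z=Z(w_0\wedge\ldots\wedge w_j)$ with generic invariant forms $w_i$. Dependence at a given point of $U$ is a condition of codimension $d-j$ on these forms. So $\dim(Z\setminus U_0)<j$, while $Z$ is empty or has pure dimension $j$. Thus $Z\cap U_0$ is dense in $Z$.

The forms $w_i$ are logarithmic on $U_0$. By Lemma \ref{lfam}, the sets $Z\cap U_0$ therefore belong to a family of finite type. By resolution at the generic point and Noetherian induction, their components have smooth models $Y$ whose snc compactifications have a bounded total number of strata. Apply the first paragraph to these models. \hfill$\square$

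\medskip
{\bf A distance function that avoids a subvariety.} Put $\Log x=(\log|x_1|,\ldots,\log|x_n|)$. For $a\in\R^n$, the function $\rho_a=|\Log x-a|^2$ is exhausting and strictly plurisubharmonic on $U$. Its critical points can be moved away from any subvariety, in particular from the uncontrolled part $U\setminus U_0$.

\begin{utver}\label{pavoid}
Let $\Sigma\subsetneq U$ be a closed subvariety. For generic $a\in\R^n$ and all large $R$, the critical set of $\rho_{Ra}$ on $U$ is compact and disjoint from $\Sigma$.
\end{utver}
\begin{proof}
Consider the vector bundle $\mathcal C=\{(x,u)\in U\times\C^n: w_u|_{T_xU}=0\}$, whose total space has dimension $n$. We have $d\rho_a=2\,{\rm Re}\,w_u$ with $u=\Log x-a$. So $x$ is critical for $\rho_a$ if and only if $(x,\Log x-a)\in\mathcal C$.

Call $(y,u)\in\R^n\times\R^n$ a {\it limit} of a subset of $\mathcal C$ if this subset contains a sequence $(x_\nu,u_\nu)$ with real $u_\nu\to u$ and $\Log x_\nu/R_\nu\to y$ for some $R_\nu\to\infty$.

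\smallskip
I. {\it Every limit of $\mathcal C$ satisfies $y\cdot u=0$.} We may assume that $x_\nu$ converges to a point of $X$, lying exactly on $D_1,\ldots,D_r$ with $r\geq0$. By (\ref{emon}), $y$ is in the span of $v_1,\ldots,v_r$. By continuity, the section $w_u$ of $\Omega^1_X(\log D)$ vanishes at this point. So its residues $u\cdot v_1,\ldots,u\cdot v_r$ vanish.

\smallskip
II. {\it For limits of $\mathcal C|_\Sigma$, the differences $y-u$ lie in a semialgebraic set of dimension less than $n$.} Take a resolution of a component of $\mathcal C|_\Sigma$. It has dimension at most $n-1$. Choose its snc compactification so that $u$ extends to a morphism to $\CP^n$. A subsequence of the lifted sequence converges to a point of a stratum, of codimension $r\geq0$ say.

By (\ref{emon}), $y$ lies in a subspace of dimension at most $r$ determined by the stratum. The vector $u$ is a real point of the closure of the image of the stratum. The real points of this complex variety form a set of real dimension at most $n-1-r$. As there are finitely many strata, the claim follows. Fix $a$ outside the resulting set.

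\smallskip
III. {\it There is $c$ such that $|\Log x|\leq cR$ for all $R\geq1$ and all critical points $x$ of $\rho_{Ra}$.} Otherwise take a sequence with $|\Log x_\nu|/R_\nu\to\infty$, and divide both $\Log x_\nu$ and $\Log x_\nu-R_\nu a$ by $|\Log x_\nu|$. A subsequence gives a limit $(y,y)$ with $|y|=1$, contrary to I. In particular, the critical sets are compact.

\smallskip
IV. Suppose that $\rho_{R_\nu a}$ has a critical point $x_\nu\in\Sigma$ for some $R_\nu\to\infty$. By III, a subsequence of $\Log x_\nu/R_\nu$ converges to some $y$. Then $(y,y-a)$ is a limit of $\mathcal C|_\Sigma$, contrary to the choice of $a$.
\end{proof}

{\bf Counting critical points.} We use a case of Khovanskii's finiteness theorem \cite{kh}.

\begin{lemma}\label{lkh}
Let $Y\subset\R^m$ be a smooth real algebraic set of dimension $p$, with a frame of polynomial vector fields $\xi_1,\ldots,\xi_p$. Let $\ell_1,\ldots,\ell_n$ be smooth functions on $Y$ such that all $\xi_j\ell_i$ are polynomials. Consider $p$ equations on $Y$, polynomial in the coordinates and in the $\ell_i$. The number of their nondegenerate solutions is bounded in terms of $m$, $n$ and the degrees of all polynomials involved, including the equations of $Y$.
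\end{lemma}
\begin{proof}
We recall Khovanskii's induction on $n$. For $n=0$ this is the Milnor--Thom bound. Otherwise replace $\ell_n$ in the equations by a new coordinate $t$. The equations now define a curve $\Gamma\subset Y\times\R$, and we count the transversal zeros of $g=t-\ell_n$ on it. A small generic change of constant terms preserves any given finite set of such zeros, makes $\Gamma$ smooth, and makes all zeros of $g$ transversal.

The maximal minors of the Jacobian matrix of the equations define a nonvanishing vector field $\xi$ on $\Gamma$. The function $\xi g$ is a polynomial not involving $\ell_n$, and it has opposite signs at consecutive zeros of $g$. So any finite number of zeros is at most the sum of two numbers: that of the solutions of $\xi g=c$ on $\Gamma$ for small generic $c$, and that of the noncompact components of $\Gamma$. The latter is bounded by intersecting $\Gamma$ with large generic spheres. Both counts involve only $\ell_1,\ldots,\ell_{n-1}$.
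\end{proof}

{\bf Proof of Theorem \ref{thfin}.3.} The group of units on $U$ modulo constants embeds into $H^1(U,\Z)$. Re-embedding $U$ by a basis of this group, we may assume that $n\leq b_1(U)$. So $n$ is bounded by Theorem \ref{thmain}. By Proposition \ref{pavoid}, choose $\rho=\rho_a$ whose critical set is a compact subset of $U_0$.

By Lemma \ref{lfam}, $U_0$ is a closed subvariety of some $\C^m$, with $m$ and the degrees of its equations bounded. It has a frame of polynomial vector fields of bounded degree. Every logarithmic 1-form, in particular every $dx_i/x_i$, takes polynomial values of bounded degree on this frame. Thus the real manifold $U_0$ and the functions $\ell_i=\log|x_i|$ satisfy the assumptions of Lemma \ref{lkh}, with bounded data.

Take a function $\varphi$ with compact support in $U_0$, equal to 1 near the critical set of $\rho$. Let $\lambda$ be a small generic real linear function on $\C^m$. Then $\rho+\varphi\lambda$ is exhausting and strictly plurisubharmonic on $U$, and all its critical points lie in the interior of $\{\varphi=1\}$. They are therefore critical points of $\rho+\lambda$ on $U_0$, which are nondegenerate by Sard's theorem. Since $\rho$ is quadratic in the $\ell_i$, Lemma \ref{lkh} bounds their number. \hfill$\square$

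\section{Discussion}\label{sdisc}

{\bf The constant.} We do not expect $C_d$ to be close to optimal. For complements of hyperplane arrangements, \cite[Theorem 5.4]{sw} gives the sharp constant $3^d$.

\smallskip
1. Does $\sum_ib_i(U)\leq3^d|e(U)|$ hold for all very affine manifolds with $e(U)\ne0$?

\smallskip
The volume cannot be used to prove this, since $(\C\setminus\{0,1\})^d$ has volume $d!$. The same example shows that the constant in Theorem \ref{thvol} is optimal up to a factor $e^d$.

\smallskip
2. Can $N(d,k)$ in Theorem \ref{thfin}.3 be taken linear in $k$? Our linear bound uses weights, and so says nothing about coefficients in a finite field.

\medskip
{\bf Arbitrarily singular varieties.} For a singular variety $V$, the ML degree does not bound the Betti numbers. Indeed, plane curves with a Horn uniformization have ML degree one and arbitrarily many punctures. A better candidate is the signed Euler characteristic of intersection cohomology, which bounds the ML degree from above \cite{bw2}.

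\smallskip
3. When this number is nonzero, does it bound $\sum_i\dim IH^i(V)$?

\smallskip
Theorem \ref{thfill} already allows any singularities. The missing part is a singular version of Theorem \ref{thvol}.

\medskip
{\bf Other ambient spaces.} For subvarieties of ball quotients, boundedness results based on Euler characteristics were obtained in \cite{am}. Example \ref{exdehn} shows that in a torus one has to allow for fillings.

\smallskip
4. Does Theorem \ref{thmain} extend to smooth subvarieties of semiabelian varieties? The Mellin transform is no longer exact there, so Corollary \ref{cmel} needs a substitute.

\end{document}
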